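\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bD}{\boldsymbol{D}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\bPsi}{\boldsymbol{\Psi}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Crack tip inertia derived from elastodynamics and Griffith's criterion: The clamped strip in tension}
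\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A straight mode one crack is driven along a clamped elastic strip by Griffith's criterion. We prove that when the stored energy is close to the fracture toughness the tip obeys Newton's second law with an explicit, velocity dependent mass. This justifies, with error bounds, the equation of motion proposed by Marder in 1991. For every load above threshold and all initial data of finite energy the mean crack speed tends to the Rayleigh speed, and the tip falls behind a Rayleigh wave by at most a multiple of $\log\log t$. The results hold in a class of evolutions that contains the classical ones and in which existence is proved for all time.
\end{abstract}

\section{Introduction}

A running crack is a free boundary for the elastic wave equation. The tip draws energy from the field around it, and every change in its motion sends waves back into that field. Write $\ell(t)$ for the position of the tip, $\G$ for the dynamic energy release rate and $\G_c$ for the fracture toughness. Field and tip are coupled through Griffith's criterion
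\begin{equation}\label{griffith}
\dot\ell\geq0,\qquad \G\leq\G_c,\qquad(\G-\G_c)\,\dot\ell=0 .
\end{equation}
As long as the emitted waves do not return, $\G$ does not involve the acceleration of the tip. The tip then has no inertia and \eqref{griffith} is a differential equation of first order, see \cite{Kostrov}, \cite{Eshelby69}, \cite{Freund}. For tensile cracks the limiting velocity is the Rayleigh speed $c_R$, see \cite{Stroh}, \cite{Freund}.

The situation is different in a long strip held between rigid grips. The material ahead of the tip stores an energy $W$ per unit length, and a steady crack has $\G=W$ whatever its speed \cite{Nilsson}. So there is no steady motion when $W>\G_c$, and the tip interacts for all time with its own reflected waves. Marder \cite{Marder} and Liu and Marder \cite{LiuMarder} proposed that the crack then passes slowly through the family of steady states and acquires a mass,
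\begin{equation}\label{marder}
m(\dot\ell)\,\ddot\ell=W-\G_c ,
\end{equation}
so that it accelerates toward $c_R$. They computed $m$ and gave the approximation $m(V)\approx Whc_d^{-2}(1-V^2/c_R^2)^{-2}$, where $h$ is the half width of the strip and $c_d$ is the dilatational wave speed, see also \cite{MarderGross}. The prediction was confirmed in the experiments of Goldman, Livne and Fineberg \cite{Goldman} and is reviewed in \cite{FinebergBouchbinder}.

The derivation of \eqref{marder} is formal. It presupposes that the acceleration is small and that the field stays close to a steady one. Neither is evident, since the strip has no damping and the tip responds instantly to each wave that reaches it. In this paper we deduce \eqref{marder} from plane elastodynamics and \eqref{griffith} without these assumptions.

Earlier mathematical work treats the wave equation on domains with a prescribed growing crack \cite{NicaiseSandig}, \cite{DalMasoLarsen}, and the existence of crack motions of constrained regularity under a weakened form of \eqref{griffith}, see \cite{DLT16}, \cite{DLT19}. The coupled problem and its slow limit are understood for the one dimensional peeling test \cite{DLN}, \cite{LazzaroniNardini}. Linearized perturbations of a steady crack in a strip are studied in \cite{Movchan}. To our knowledge there is no earlier proof of \eqref{marder}, of the approach to the Rayleigh speed in a strip, or of the nonlinear stability of steady cracks there. We show the following.
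\begin{itemize}
\item Let $W-\G_c$ be of size $\eps$ and vary on the length scale $1/\eps$. A crack that starts from a steady state, or from rest, stays within a bounded distance of the solution of \eqref{marder} while it travels a distance of order $1/\eps$. The field stays within $O(\eps)$ of a steady field in the energy norm.
\item For any constant $\G_c<W$ and any data of finite energy, $c_Rt-\ell(t)=O(\log\log t)$.
\item Steady cracks are stable at every speed below $c_R$. A crack entering slowly toughening material stops where the \emph{average} toughness along its path equals $W$.
\end{itemize}
The model is the standard one for a straight crack. The path is prescribed, the toughness does not depend on speed, contact between the crack faces is ignored, and $\dot\ell\leq c_R$.

The analysis combines the balance of energy with the balance of Eshelby's field momentum \cite{Eshelby70}. Its outline follows the energy--momentum method for solitary waves \cite{GSS} and the derivations of effective particle dynamics in \cite{KKS}, \cite{FGJS}. That theory does not apply to a crack, because the translation mode of a steady crack has infinite energy. In particular the distance to the steady family gives no pointwise bound on the error in the tip velocity. The main new step, carried out in section \ref{s:tip}, measures the motion of the tip separately at every length scale. This exhibits the uncontrolled term as a time derivative, up to an error that is quadratic in the perturbation.

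The paper is organized as follows. Section \ref{s:model} formulates the evolution and section \ref{s:mass} defines the effective mass. The principal results are stated in section \ref{s:results}. Existence is established in section \ref{s:existence} and the steady cracks are analyzed in section \ref{s:spectrum}. Section \ref{s:tip} relates tip velocity to field momentum. The equation of motion is proved in section \ref{s:convergence}, and terminal velocity, stability and arrest are treated in section \ref{s:terminal}. Section \ref{s:conclusions} contains concluding remarks.

\section{Elastodynamics with a running crack}\label{s:model}

We consider plane strain in an isotropic material with unit density and Lam\'e moduli $\mu>0$, $3\lambda+2\mu>0$. The strain is $\mathcal{E}\bu$ and the stress is $\sigma=\mathbb{C}\mathcal{E}\bu=\lambda(\operatorname{div}\bu)I_2+2\mu\mathcal{E}\bu$. By mode one symmetry we work in the upper half $D=\bbR\times(0,h)$ of the strip, with coordinates $(x,y)$. All energies, including $W$, $\G$ and $\G_c$, refer to this half. The crack is $\{x<\ell(t),\,y=0\}$ and the grip is raised by $u_*>0$. The displacement $\tilde\bu$ solves
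\begin{equation}\label{strong}
\begin{aligned}
&\tilde\bu_{tt}=\operatorname{div}\sigma\ \hbox{ in }D,\qquad \tilde\bu=u_*\be^2\ \hbox{ on }y=h,\qquad\sigma_{12}=0\ \hbox{ on }y=0,\\
&\sigma_{22}=0\ \hbox{ on }\{x<\ell(t),\,y=0\},\qquad \tilde u_2=0\ \hbox{ on }\{x>\ell(t),\,y=0\}.
\end{aligned}
\end{equation}
The energy per unit length far ahead of the tip is $W=(\lambda+2\mu)u_*^2/(2h)$. The toughness $\G_c(x)$ is bounded and Lipschitz, and the driving force is
\[
F(x)=W-\G_c(x).
\]
We write $\partial=\partial_x$, and $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ inner product and norm.

\subsection{Energy and field momentum}
Displacement and material velocity are viewed from the tip,
\[
\bu(t)(x,y)=\tilde\bu(x+\ell(t),y,t)-u_*\be^2,\qquad \bv(t)(x,y)=\tilde\bu_t(x+\ell(t),y,t).
\]
Fix $\bar\bu=-u_*\,\vartheta(x)(1-y/h)\be^2$, where $\vartheta$ is smooth, vanishes for $x\leq-1$ and equals one for $x\geq0$. The admissible displacements are $\mathcal{A}=\bar\bu+H_0$, where
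\[
H=\{\bphi\in H^1(D;\bbR^2):\bphi=0\hbox{ on }y=h\},\qquad H_0=\{\bphi\in H:\varphi_2(x,0)=0\hbox{ for }x>0\}.
\]
For $\bu\in\mathcal{A}$ and $\bphi\in H_0$ set
\[
I(\bu)=\lim_{X\to\infty}\Big(\frac12\int_{D\cap\{x<X\}}\mathbb{C}\mathcal{E}\bu:\mathcal{E}\bu-WX\Big),\qquad
a(\bu,\bphi)=\lim_{X\to\infty}\int_{D\cap\{x<X\}}\mathbb{C}\mathcal{E}\bu:\mathcal{E}\bphi .
\]
The same formula defines $a$ on $H\times H$. The integral of $\mathbb{C}\mathcal{E}\bar\bu:\mathcal{E}\bphi$ over $\{0<x<X\}$ equals $\lambda u_*h^{-1}\int_0^h(\varphi_1(X,y)-\varphi_1(0,y))\,dy$. Hence the limits exist, $a(\bu,\cdot)$ is bounded on $H_0$, and $I(\bu+\bphi)=I(\bu)+a(\bu,\bphi)+\frac12a(\bphi,\bphi)$. The energy and the field momentum are
\[
E=\tfrac12\|\bv\|^2+I(\bu),\qquad P=-(\bv,\partial\bu).
\]

Testing \eqref{strong} with $\bphi(x-\ell(t),y)$ gives the weak form used below.

\begin{definition}\label{d:motion}
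A \emph{motion} is a triple $(\ell,\bu,\bv)$ on $[0,\infty)$ with the following properties. The function $\ell$ is Lipschitz with $\ell(0)=0$ and $0\leq\dot\ell\leq c_R$. The fields $\bu-\bar\bu$ and $\bv$ are weakly continuous in $H_0$ and $L^2$ respectively. For all $\bphi\in H_0$, in the sense of distributions in $t$,
\begin{equation}\label{weak}
\frac{d}{dt}(\bu-\bar\bu,\bphi)=(\bv+\dot\ell\,\partial\bu,\bphi),\qquad
\frac{d}{dt}(\bv,\bphi)=-a(\bu,\bphi)-\dot\ell\,(\bv,\partial\bphi).
\end{equation}
\end{definition}
The restriction $\dot\ell\leq c_R$ is the usual one, as a faster tensile tip cannot absorb energy \cite{Freund}, \cite{Broberg}.

\subsection{Griffith evolutions}
We recall the balance laws for a field that is smooth away from the tip and has the standard behavior $\nabla\tilde\bu=O(r^{-1/2})$, $\tilde\bu_t+\dot\ell\,\partial\tilde\bu=o(r^{-1/2})$ at distance $r$ from it. Let $\mathcal{T}$ and $\mathcal{W}$ be the kinetic and strain energy densities. Multiplying \eqref{strong} by $\tilde\bu_t$ and by $\partial\tilde\bu$ gives
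\[
(\mathcal{T}+\mathcal{W})_t=\operatorname{div}(\sigma\tilde\bu_t),\qquad
(-\tilde\bu_t\cdot\partial\tilde\bu)_t=\partial(\mathcal{W}-\mathcal{T})-\operatorname{div}(\sigma\,\partial\tilde\bu).
\]
Integrate outside a half circle $\Gamma_r$ that moves with the tip and has normal $\bn$ pointing away from it. The lines $y=0$ and $y=h$ do not contribute. As $r\to0$ both fluxes through $\Gamma_r$ are expressed by the energy release rate
$\G=\lim_{r\to0}\int_{\Gamma_r}\big((\mathcal{T}+\mathcal{W})n_1-\sigma\bn\cdot\partial\tilde\bu\big)\,ds$,
and one obtains
\begin{equation}\label{balance}
\dot E=(W-\G)\,\dot\ell,\qquad \dot P=W-\G ,
\end{equation}
see \cite{Eshelby70}, \cite{Freund}. We call a motion \emph{classical} if $E$ and $P$ are locally absolutely continuous and \eqref{balance} and \eqref{griffith} hold almost everywhere. We work in the following larger class, which asks for no regularity beyond finite energy.

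\begin{definition}\label{d:griffith}
A motion is a \emph{Griffith evolution} if there is a nondecreasing function $R$ with $R(0)=0$ such that
\[
\bar E(t)=E(0)+\int_0^{\ell(t)}F(x)\,dx\qquad\hbox{and}\qquad \bar P(t)=P(0)+\int_0^tF(\ell(t'))\,dt'+R(t)
\]
satisfy
\begin{equation}\label{defect}
E(t)+c_R\,|P(t)-\bar P(t)|\leq\bar E(t)\qquad\hbox{for all }t\geq0 .
\end{equation}
\end{definition}

Every classical motion is a Griffith evolution, with $R=\int_0^t(\G_c-\G)$, $E=\bar E$ and $P=\bar P$. Conversely, suppose a Griffith evolution satisfies \eqref{balance} and the energy equality $E=\bar E$. Then $P=\bar P$, and \eqref{griffith} follows. Inequality \eqref{defect} allows energy to be lost to arbitrarily short waves, and these may carry no more momentum than Rayleigh waves of the same energy. Bounding other defects by the energy defect is a device known from dissipative solutions in fluid mechanics \cite{FGSW}.

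\section{Effective mass of the crack: as determined by the steady states}\label{s:mass}

Under the Fourier transform in $x$ the form
\[
a_V(\bu,\bphi)=a(\bu,\bphi)-V^2(\partial\bu,\partial\bphi)
\]
is given on $H$ by $a_V(\bphi,\bphi)=\frac1{2\pi}\int_{\bbR} q_{V,k}(\hat\bphi(k,\cdot))\,dk$, with the Hermitian form
\[
q_{V,k}(\bpsi)=\int_0^h\lambda|ik\psi_1+\psi_2'|^2+2\mu\big(k^2|\psi_1|^2+|\psi_2'|^2\big)+\mu|\psi_1'+ik\psi_2|^2-V^2k^2|\bpsi|^2\,dy
\]
acting on $\bpsi\in H^1((0,h);\mathbb{C}^2)$ with $\bpsi(h)=0$. Let $q^\infty_V$ be the same expression with $k=1$, integrated over $(0,\infty)$. We use the following classical facts about the elastic half plane, see \cite{Achenbach}, \cite{DermenjianGuillot}.
\begin{quote}
The form $q_0^\infty$ is coercive on $H^1((0,\infty);\mathbb{C}^2)$. The bottom of the spectrum of the associated operator on $L^2$ is the simple isolated eigenvalue $c_R^2<\mu$. Its eigenfunction, the Rayleigh wave, has the form $\bpsi_R=\boldsymbol{b}\,e^{-\beta y}+\boldsymbol{b}'e^{-\beta'y}$ with $\boldsymbol{b}\neq0$ and $\beta'>\beta=(1-c_R^2/\mu)^{1/2}$. It can be normalized so that its second component equals one at $y=0$.
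\end{quote}
Put $\delta=1-V^2/c_R^2$. Extension by zero and scaling give $q_{c_R,k}\geq0$. Together with Poincar\'e's inequality this shows, for $|V|\leq c_R$, that
\begin{equation}\label{coercive}
q_{V,k}=(1-\delta)\,q_{c_R,k}+\delta\,q_{0,k},\qquad q_{V,k}(\bpsi)\geq c\,\delta\,\big(\|\bpsi'\|^2+(1+k^2)\|\bpsi\|^2\big).
\end{equation}
So $a_V$ is nonnegative on $H$ for $|V|\leq c_R$ and coercive for $|V|<c_R$.

For $|V|<c_R$ the \emph{steady crack} $\bU_V$ is the unique minimizer in
\[
L(V)=\min_{\bu\in\mathcal{A}}\Big\{I(\bu)-\tfrac12V^2\|\partial\bu\|^2\Big\}.
\]
It is characterized by
\begin{equation}\label{EL}
a_V(\bU_V,\bphi)=0\qquad\hbox{for all }\bphi\in H_0,
\end{equation}
so $\bU_V-\bar\bu\in H_0$ depends smoothly on $V$, and $(Vt,\bU_V,-V\partial\bU_V)$ solves \eqref{weak}. The momentum, energy and \emph{effective mass} of the steady crack are
\[
p(V)=V\|\partial\bU_V\|^2=-L'(V),\qquad e(V)=L(V)+Vp(V),\qquad m(V)=p'(V).
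\]
Since $e'(V)=Vm(V)$, this is the mass given by the adiabatic energy balance of \cite{LiuMarder}. Completing the square gives, for every $(\bu,\bv)\in\mathcal{A}\times L^2$,
\begin{equation}\label{square}
E-VP=L(V)+Q_V,\qquad Q_V=\tfrac12\|\bv+V\partial\bu\|^2+\tfrac12a_V(\bu-\bU_V,\bu-\bU_V).
\end{equation}
By \eqref{coercive}, $Q_V$ is comparable to $\|\bu-\bU_V\|_{H^1}^2+\|\bv+V\partial\bU_V\|^2$, uniformly for $V$ in compact subsets of $(-c_R,c_R)$.

The mass is determined by the normal stiffness of the layer,
\[
Z(V,k)=\min\{q_{V,k}(\bpsi):\ \bpsi(h)=0,\ \psi_2(0)=1\},
\]
which is found by solving a linear ordinary differential equation with constant coefficients.

\begin{proposition}\label{p:mass}
For $|V|<c_R$ we have $m(V)=-L''(V)>0$ and
\begin{equation}\label{Lformula}
L(V)=L(0)+\frac W\pi\int_0^\infty\log\frac{Z(V,k)}{Z(0,k)}\,\frac{dk}{k^2}.
\end{equation}
As $V\to c_R$,
\begin{equation}\label{Lasym}
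L(V)=-\frac{2\beta hW}{\pi}\,\log\log\frac1\delta+O(1).
\end{equation}
In particular $p$ is an odd increasing diffeomorphism of $(-c_R,c_R)$ onto $\bbR$.
\end{proposition}

The proof is in section \ref{s:spectrum}. The energy of the steady crack was already evaluated in \cite{LiuMarder}. We derive \eqref{Lformula} because we need \eqref{Lasym} and the spectral information behind it. Note that \eqref{Lasym} rules out a lower bound $m\geq c\,\delta^{-2}$. So the approximation quoted after \eqref{marder} is not valid asymptotically at $c_R$.

\section{Motion of the crack tip}\label{s:results}

We first record that the class of evolutions under study is never empty.

\begin{proposition}[Existence]\label{p:existence}
For all initial data $(\bu(0),\bv(0))\in\mathcal{A}\times L^2$ there is a Griffith evolution on $[0,\infty)$.
\end{proposition}

We do not claim that this evolution is unique or classical. The statements that follow hold for \emph{every} Griffith evolution, and so for every classical motion.

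Let $f$ be bounded and Lipschitz, let $0<\eps\leq1$, and take
\begin{equation}\label{slow}
\G_c(x)=W-\eps f(\eps x).
\end{equation}
A homogeneous strip loaded slightly above threshold corresponds to $f=1$. Given $V_0\in[0,c_R)$, let $X(\tau)$ solve
\begin{equation}\label{newton}
m(X')X''=f(X),\qquad X(0)=0,\quad X'(0)=V_0 .
\end{equation}
The solution is global by Proposition \ref{p:mass}. Then $z(t)=X(\eps t)/\eps$ solves \eqref{marder}, with velocity $V(t)=X'(\eps t)$. Our main result is the following.

\begin{proposition}[Equation of motion]\label{p:newton}
Suppose $X'\geq0$ on $[0,T]$. There is a constant $C$, depending only on $f$, $V_0$, $T$, $\lambda$, $\mu$, $h$ and $u_*$, with the following property. For every Griffith evolution with toughness \eqref{slow} whose initial data satisfy $Q_{V_0}\leq\eta^2$, $0\leq\eta\leq1$, and for all $0\leq t'\leq t\leq T/\eps$,
\begin{align}
\|\bu(t)-\bU_{V(t)}\|_{H^1}+\|\bv(t)+V(t)\,\partial\bU_{V(t)}\|&\leq C(\eps+\eta),\label{fieldbound}\\
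\big|\ell(t)-\ell(t')-\big(z(t)-z(t')\big)\big|&\leq C(\eps+\eta)(1+t-t').\label{tipbound}
\end{align}
\end{proposition}

Thus the mean tip velocity over any time interval of length at least one agrees with \eqref{marder} up to $O(\eps+\eta)$, and $\eps\,\ell(\tau/\eps)\to X(\tau)$ uniformly on $[0,T]$ at the same rate. A crack released from static equilibrium has $V_0=0$ and $\eta=0$.

The next result requires no small parameter.

\begin{proposition}[Terminal velocity]\label{p:terminal}
Let $\G_c<W$ be constant. For every Griffith evolution there is a constant $C$ such that
\begin{equation}\label{loglog}
c_Rt-\frac{2\beta hW}{\pi(W-\G_c)}\log\log t-C\leq\ell(t)\leq c_Rt\qquad\hbox{for }t\geq3 .
\end{equation}
If the initial data are those of a steady crack with speed $V_0\in[0,c_R)$, then $\ell(t)\geq z(t)$ for all $t\geq0$, where $z$ solves \eqref{marder} with $z(0)=0$ and $\dot z(0)=V_0$.
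\end{proposition}

The upper bound in \eqref{loglog} is part of Definition \ref{d:motion}. The content is the lower bound, which shows that reflected waves cannot hold the crack at a lower mean speed.

\begin{proposition}[Stability and arrest]\label{p:arrest}
{\rm(i)} If $\G_c\equiv W$, then every Griffith evolution satisfies $Q_V(t)\leq Q_V(0)$ for all $t\geq0$ and all $V\in[0,c_R)$.

{\rm(ii)} Assume \eqref{slow} with $f(0)>0$. Suppose that $X\mapsto\int_0^Xf$ has a first positive zero $X_*$ and that $f(X_*)<0$. Then there is $C$ independent of $\eps$ such that every Griffith evolution with initial data $(\bU_0,0)$ satisfies
\[
X_*/\eps-C\leq\lim_{t\to\infty}\ell(t)\leq X_*/\eps .
\]
\end{proposition}

A quasistatic crack would stop at the first zero of $f(\eps x)$. By (ii) the dynamic crack runs farther by a distance of order $1/\eps$, and to leading order all the energy it has accumulated is spent on new surface. The role of kinetic energy in arrest was pointed out, for a beam model, in \cite{Kanninen}.

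\section{Existence of Griffith evolutions}\label{s:existence}

We prove Proposition \ref{p:existence} with a Galerkin scheme in the moving frame, in which the tip is given a momentum $\theta_n$ and an energy $K_n(\theta_n)$ of its own. Write $\theta^\pm=\max(\pm\theta,0)$ and set
\[
K_n(\theta)=c_R\int_0^\theta\min(1,n\tau^+)\,d\tau,\qquad\hbox{so that}\qquad K_n\geq0,\quad K_n(\theta)\geq c_R(\theta^+-1/n).
\]
Let $H_0^n$ be increasing finite dimensional subspaces whose union is dense in $H_0$, and hence in $L^2$. Choose data in $(\bar\bu+H^n_0)\times H^n_0$ that converge strongly to the given ones. Let $\bu_n\in\bar\bu+H_0^n$ and $\bv_n\in H_0^n$ solve \eqref{weak} for all $\bphi\in H_0^n$, coupled with
\[
\dot\ell_n=K_n'(\theta_n),\qquad\dot R_n=n\,\theta_n^-,\qquad\theta_n=\bar P_n-P_n,\qquad\ell_n(0)=R_n(0)=0 .
\]
Here $\bar E_n$ and $\bar P_n$ are formed as in Definition \ref{d:griffith}. This is a locally Lipschitz system of ordinary differential equations, and $0\leq\dot\ell_n\leq c_R$.

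Take $\bphi=\dot\bv_n$ in the first equation of \eqref{weak} and $\bphi=\dot\bu_n$ in the second. Subtracting gives $\dot E_n=\dot\ell_n\dot P_n$. Since $\dot\ell_n\dot R_n=0$, the derivative of $E_n+K_n(\theta_n)$ is $F(\ell_n)\dot\ell_n$. Therefore
\begin{equation}\label{galerkin}
E_n+K_n(\theta_n)=\bar E_n .
\end{equation}
By \eqref{square} with $V=0$, this bounds $\bu_n-\bar\bu$ in $H_0$, $\bv_n$ in $L^2$, and $P_n$, on each interval $[0,T]$ and uniformly in $n$. The function $R_n$ increases only while $\bar P_n<P_n$, so it is uniformly bounded as well. Hence the solution is global and $\int_0^T\theta_n^-\,dt=R_n(T)/n\to0$.

For fixed $\bphi\in\bigcup_nH_0^n$ the functions $(\bu_n-\bar\bu,\bphi)$ and $(\bv_n,\bphi)$ are uniformly Lipschitz on $[0,T]$ for large $n$. By the theorems of Arzel\`a--Ascoli and Helly we may pass to a subsequence along which:
\begin{itemize}
\item $\bu_n(t)-\bar\bu$ and $\bv_n(t)$ converge weakly for every $t$, to weakly continuous limits;
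\item $\ell_n\to\ell$ locally uniformly and $\dot\ell_n\to\dot\ell$ weakly$^*$ in $L^\infty$;
\item $R_n\to R$ pointwise and $\theta_n^-\to0$ almost everywhere.
\end{itemize}
In \eqref{weak} the factors multiplying $\dot\ell_n$ converge pointwise and boundedly. So the limit is a motion.

For $V=\pm c_R$, \eqref{galerkin} gives
\[
E_n-VP_n+V\bar P_n\leq E_n+c_R|\theta_n|\leq\bar E_n+c_R(1/n+\theta_n^-).
\]
Because $a_{V}\geq0$, the functional $E-VP=\frac12\|\bv+V\partial\bu\|^2+I(\bu)-\frac12V^2\|\partial\bu\|^2$ is convex and continuous, hence weakly lower semicontinuous. This proves \eqref{defect} for almost every $t$. Replace $R$ on $(0,\infty)$ by its right continuous version. Approaching any $t>0$ from the right and using lower semicontinuity again gives \eqref{defect} at $t$. Proposition \ref{p:existence} is proved.

\section{Spectrum of the steady crack}\label{s:spectrum}

In this section we prove Proposition \ref{p:mass} together with the estimates needed in section \ref{s:tip}. Write $\bU=\bU_V$ and
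\[
\bPhi=\partial_V\bU\in H_0,\qquad\bPsi=\partial_V(V\partial\bU)=\partial\bU+V\partial\bPhi\in L^2 .
\]
Differentiating \eqref{EL} gives
\begin{equation}\label{Phi}
a_V(\bPhi,\bphi)=2V(\partial\bU,\partial\bphi)\qquad\hbox{for all }\bphi\in H_0 ,
\end{equation}
and consequently
\begin{equation}\label{mpos}
m=\|\partial\bU\|^2+2V(\partial\bU,\partial\bPhi)=\|\partial\bU\|^2+a_V(\bPhi,\bPhi)>0 .
\end{equation}
Let $\Pi_0$ be the Fourier projection onto $|k|<2$, and for $j\geq1$ let $\Pi_j$ be the projection onto $2^j\leq|k|<2^{j+1}$.

\begin{proposition}\label{p:dyadic}
Uniformly for $j\geq0$ and for $V$ in compact subsets of $(-c_R,c_R)$,
\begin{equation}\label{dyadic}
C^{-1}2^{-j/2}\leq\|\Pi_j\partial\bU\|\leq C2^{-j/2},\qquad\|\Pi_j\bPhi\|_{H^1}+\|\Pi_j\bPsi\|\leq C2^{-j/2}.
\end{equation}
\end{proposition}

We write $A\asymp B$ when $A/B$ lies between two positive constants. Until the last part of this section the constants are locally uniform in $V$.

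Let $\bpsi_k$ be the minimizer defining $Z=Z(V,k)$. A trial function supported in a layer of thickness $h/(1+|k|)$ gives $Z\leq C(1+|k|)$. Combining this with \eqref{coercive} and $1\leq2\|\bpsi_k\|\|\bpsi_k'\|$ we find
\begin{equation}\label{Zsize}
Z\asymp1+|k|,\qquad\|\bpsi_k\|^2\asymp(1+|k|)^{-1}.
\end{equation}
Let $H_{00}=\{\bphi\in H:\varphi_2(\cdot,0)=0\}\subset H_0$. Each $\bphi\in H$ splits as
\begin{equation}\label{split}
\hat\bphi(k,\cdot)=\hat\varphi_2(k,0)\,\bpsi_k+\widehat{\bphi^\circ}(k,\cdot),\qquad\bphi^\circ\in H_{00},
\end{equation}
and the two parts are $q_{V,k}$-orthogonal for almost every $k$.

\paragraph{The steady field.}
Let $T_r\bu=\bu(\cdot+r,\cdot)$. For $r\geq0$ this shift shortens the crack, so it maps $\mathcal{A}$ and $H_0$ into themselves. Moreover $I(T_r\bu)=I(\bu)+Wr$ and $a_V(T_r\bu,T_r\bphi)=a_V(\bu,\bphi)$. For $r\in\bbR$ put
\[
\bD_r=T_r\bU-\bU\in H,\qquad\hat\bD_r=\frac{e^{ikr}-1}{ik}\,\widehat{\partial\bU}.
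\]
Expanding the functional that defines $L(V)$ about its minimizer gives the exact identity
\begin{equation}\label{helix}
a_V(\bD_r,\bD_r)=2Wr\qquad(r\geq0).
\end{equation}
One sided shifts are used for mixed boundary value problems in \cite{Savare}, and \eqref{helix} says that $r\mapsto\bD_r$ is a screw line in the sense of \cite{vNS}.

The space $H_{00}$ is invariant under all shifts. So by \eqref{EL} the field $\bD_1$ is $a_V$-orthogonal to it, and $\bD_1^\circ=0$. Hence $\widehat{\partial\bU}(k,\cdot)=\gamma(k)\bpsi_k$ for a scalar function $\gamma$, and $|\gamma|$ is even because $\bU$ is real. Since $\int_{\bbR}(1-\cos kr)k^{-2}dk=\pi|r|$, identity \eqref{helix} becomes
\[
\int_{\bbR}\frac{1-\cos kr}{k^2}\,\big(Z|\gamma|^2-2W\big)\,dk=0\qquad\hbox{for all }r\in\bbR .
\]
Take second differences in $r$ with step one. It follows that the even integrable function $(1-\cos k)k^{-2}(Z|\gamma|^2-2W)$ has zero Fourier transform. Therefore, almost everywhere,
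\begin{equation}\label{white}
Z|\gamma|^2=2W,\qquad\nu(k):=\|\widehat{\partial\bU}(k,\cdot)\|^2=\frac{2W\|\bpsi_k\|^2}{Z}\asymp\frac1{1+k^2}.
\end{equation}
This proves the first estimate in \eqref{dyadic}. Next, $\partial_VZ=-2Vk^2\|\bpsi_k\|^2$, so
\[
-L'(V)=\frac V\pi\int_0^\infty\nu\,dk=-\frac W\pi\int_0^\infty\partial_V\log Z(V,k)\,\frac{dk}{k^2}.
\]
The integrand has one sign, and integration in $V$ gives \eqref{Lformula}.

\paragraph{The derivative with respect to speed.}
We estimate the two parts of $\bPhi$ in \eqref{split} separately. Testing \eqref{Phi} with $\Pi_j\bPhi^\circ\in H_{00}$ gives
\[
\|\Pi_j\bPhi^\circ\|_{H^1}\leq C\|\Pi_j\partial\bU\|\leq C2^{-j/2}.
\]
With $\omega(k)=\hat\Phi_2(k,0)$ we have $Z|\omega|^2\in L^1(\bbR)$, and it remains to show that
\begin{equation}\label{trace}
\int_{2^j\leq|k|<2^{j+1}}Z|\omega|^2\,dk\leq C2^{-j}\qquad(j\geq1).
\end{equation}
Consider $b(r)=a_V(\bD_r,\bPhi)$ and $N(r)=\|\partial\bD_r\|^2$ for $r\in\bbR$. Let $r\geq0$. Then $\bD_r\in H_0$, and \eqref{Phi} gives $b(r)=2V(\partial\bU,\partial\bD_r)=-VN(r)$. On the other hand \eqref{EL} gives
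\[
b(-r)=-a_V(\bD_r,T_r\bPhi)=a_V(\bU,T_r\bPhi)-a_V(\bU,\bPhi)=0 .
\]
Thus $b'=-VN'\,\mathbf{1}_{r>0}$. Here $N'(r)=\frac1\pi\int_{\bbR} k\,\nu(k)\sin kr\,dk$ in the $L^2$ sense. By \eqref{white} and Plancherel's theorem, for $0<\tau\leq1$,
\[
\int_{\bbR}|N'(r+\tau)-N'(r)|^2\,dr\leq C\int_{\bbR}\frac{\min(k^2\tau^2,1)}{k^2}\,dk\leq C\tau .
\]
We also have $\int_0^\tau|N'|^2\,dr\leq C\tau$. Indeed, the frequencies $|k|>1/\tau$ contribute a function of squared $L^2$ norm at most $C\tau$. The remaining ones contribute a bounded function on $(0,\tau)$, because $|\sin kr|\leq|k|\tau$ there. The two bounds together give
\[
\int_{\bbR}|b'(r+\tau)-b'(r)|^2\,dr\leq C\tau .
\]
The Fourier transform of $b'$ is $Z\gamma\bar\omega$, whose squared modulus is $2WZ|\omega|^2$ by \eqref{white}. Hence $\int|e^{ik\tau}-1|^2Z|\omega|^2\,dk\leq C\tau$, and the choice $\tau=2^{-j}$ gives \eqref{trace}. The bound for $\bPsi$ follows from those for $\partial\bU$ and $\bPhi$. Proposition \ref{p:dyadic} is proved.

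\paragraph{Behavior near the Rayleigh speed.}
From here on the constants are uniform in $|V|<c_R$. By \eqref{coercive} we have $(1-Ck^2)q_{0,k}\leq q_{V,k}\leq q_{0,k}$. So for a fixed small $k_0>0$ the range $0<k\leq k_0$ contributes $O(1)$ to \eqref{Lformula}. We claim that
\begin{equation}\label{Zrayleigh}
Z(V,k)\asymp k\,\big(\delta+e^{-2\beta hk}\big)\qquad(k\geq k_0).
\end{equation}
By scaling, $Z(V,k)/k$ is the minimum of $q^\infty_V=(1-\delta)q^\infty_{c_R}+\delta q_0^\infty$ over all $\bpsi$ that vanish for $y\geq kh$ and have $\psi_2(0)=1$.

For the upper bound take $\bpsi=(1-\rho)\bpsi_R$, where $\rho$ vanishes for $y\leq(k-k_0)h$, equals one for $y\geq kh$, and is affine in between. Then $q_0^\infty(\bpsi)\leq C$. Since $\bpsi_R$ lies in the kernel of $q^\infty_{c_R}$, also $q^\infty_{c_R}(\bpsi)=q^\infty_{c_R}(\rho\bpsi_R)\leq Ce^{-2\beta hk}$.

For the lower bound write an admissible $\bpsi$ as $c_0\bpsi_R+\bpsi^\perp$, with $\bpsi^\perp$ orthogonal to $\bpsi_R$ in $L^2$. The eigenvalue $c_R^2$ is simple and isolated, so
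\[
q_V^\infty(\bpsi)\geq q^\infty_{c_R}(\bpsi)=q^\infty_{c_R}(\bpsi^\perp)\geq c\,\|\bpsi^\perp\|^2_{H^1}.
\]
If $|c_0|\leq1/2$ then $|\psi^\perp_2(0)|\geq1/2$. If $|c_0|>1/2$ we use that $\bpsi^\perp=-c_0\bpsi_R$ for $y\geq kh$. In both cases $\|\bpsi^\perp\|_{H^1}\geq ce^{-\beta hk}$. In addition $q_V^\infty(\bpsi)\geq\delta q_0^\infty(\bpsi)\geq c\delta$, and \eqref{Zrayleigh} follows.

For $k\geq k_0$ the logarithm in \eqref{Lformula} therefore equals $-\min\{2\beta hk,\log(1/\delta)\}+O(1)$. Integration against $dk/k^2$ gives \eqref{Lasym}. Since $L\to-\infty$, the increasing odd function $p=-L'$ is unbounded. This completes the proof of Proposition \ref{p:mass}.

\section{Relation between tip velocity and field momentum}\label{s:tip}

This section shows that the field momentum determines the tip velocity, up to a time derivative and a quadratic error. Only the wave equation \eqref{weak} is used.

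\begin{proposition}\label{p:tip}
Let $(\ell,\bu,\bv)$ be a motion. Let $V(t)$ be a Lipschitz function on a time interval with $0\leq V\leq\bar V<c_R$ and $|\dot V|\leq M$, and put $Q=Q_{V(t)}$. There is a locally Lipschitz function $Y$ with $|Y|\leq C(\sqrt Q+Q)$ such that
\begin{equation}\label{tipidentity}
m(V)\,(\dot\ell-V)=P-p(V)+\dot Y+O(Q+\dot V^2)\qquad\hbox{for a.e. }t .
\end{equation}
The constants depend only on $\bar V$, $M$, $\lambda$, $\mu$, $h$ and $u_*$.
\end{proposition}

To prove this we evaluate $\bU$, $\bPhi$, $\bPsi$ at $V(t)$ and set
\[
s=\dot\ell-V,\qquad\bw=\bu-\bU,\qquad\bz=\bv+V\partial\bU .
\]
Then $\|\bw\|_{H^1}^2+\|\bz\|^2\asymp Q$ and
\begin{equation}\label{Pexpand}
P-p(V)=V(\partial\bw,\partial\bU)-(\bz,\partial\bU)-(\bz,\partial\bw).
\end{equation}
By \eqref{weak}, $\bw$ is locally Lipschitz with values in $L^2$ and $\bz$ is locally Lipschitz with values in the dual of $H_0$. This justifies the product rule below. Using \eqref{EL} we obtain, for $\bphi\in H_0$,
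\begin{equation}\label{perturbation}
\begin{aligned}
\dot\bw&=s\,\partial\bU+\bA,&\bA&=\bz+\dot\ell\,\partial\bw-\dot V\bPhi,\\
\langle\dot\bz,\bphi\rangle&=s\,V(\partial\bU,\partial\bphi)+B(\bphi),\qquad&B(\bphi)&=-a(\bw,\bphi)-\dot\ell\,(\bz,\partial\bphi)+\dot V(\bPsi,\bphi).
\end{aligned}
\end{equation}

\paragraph{The linear functional.}
Let $Y_1=(\bz,\bPhi)+(\bw,\bPsi)$, so that $|Y_1|\leq C\sqrt Q$. On differentiating, the two terms $\pm\dot V(\bPhi,\bPsi)$ cancel. Writing $\dot\ell=V+s$ we find
\[
\begin{aligned}
\dot Y_1={}&s\big[V(\partial\bU,\partial\bPhi)+(\partial\bU,\bPsi)\big]+s\,g+O(|\dot V|\sqrt Q)\\
&+\big[-a(\bw,\bPhi)-V(\bz,\partial\bPhi)+(\bz,\bPsi)+V(\partial\bw,\bPsi)\big],
\end{aligned}
\]
where
\[
g=(\partial\bw,\bPsi)-(\bz,\partial\bPhi).
\]
The first bracket is $m$ by \eqref{mpos}. The second equals $-a_V(\bw,\bPhi)+(\bz,\partial\bU)+V(\partial\bw,\partial\bU)$, and by \eqref{Phi} this is $(\bz,\partial\bU)-V(\partial\bw,\partial\bU)$. In view of \eqref{Pexpand},
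\begin{equation}\label{Y1}
\dot Y_1=m\,s-(P-p(V))+s\,g+O(Q+\dot V^2).
\end{equation}
We know only that $s$ is bounded, so the direct estimate of $sg$ is $O(\sqrt Q)$. This is as large as the main term. We remove $sg$ by a quadratic correction, in the manner of a normal form \cite{Shatah}, which is built one scale at a time.

\paragraph{Decomposition into scales.}
The projections $\Pi_j$ do not preserve $H_0$, so we decompose the test functions with one sided averages. For $j\geq0$ let
\[
J_j=\int_0^\infty2^je^{-2^jr}\,T_r\,dr,\qquad\Lambda_j=J_j-J_{j-1},\qquad J_{-1}=0 .
\]
The operator $J_j$ has symbol $2^j/(2^j-ik)$. Both $J_j$ and $\partial J_j=2^j(J_j-1)$ map $H_0$ into itself. The series $\sum_j\Lambda_j$ converges strongly to the identity on $L^2$, and the symbol of $\Lambda_j$ is bounded by $C2^{-|i-j|}$ on the band of $\Pi_i$. Put
\[
\bPhi_j=\partial\Lambda_j\bPhi\in H_0,\qquad\bPsi_j=\partial\Lambda_j\bPsi,\qquad g_j=-(\bw,\bPsi_j)-(\bz,\bPhi_j).
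\]
Then $g=\sum_jg_j$, and Proposition \ref{p:dyadic} gives
\begin{equation}\label{pieces}
\|\Pi_i\bPhi_j\|_{H^1}+\|\Pi_i\bPsi_j\|\leq C\,2^{i/2}\,2^{-|i-j|}.
\end{equation}
The size of the perturbation at scale $2^{-j}$ is measured by
\[
n_i=\|\Pi_i\bw\|_{H^1}+\|\Pi_i\bz\|+|\dot V|\big(\|\Pi_i\bPhi\|+\|\Pi_i\bPsi\|\big),\qquad\alpha_j=\sum_{i\geq0}2^{-|i-j|/2}\,n_i .
\]
Orthogonality and Young's convolution inequality give
\begin{equation}\label{alpha}
\sum_j\alpha_j^2\leq C(Q+\dot V^2).
\end{equation}
From \eqref{perturbation} we also have
\begin{equation}\label{AB}
|(\bA,\bphi)|\leq C\sum_in_i\|\Pi_i\bphi\|,\qquad|B(\bphi)|\leq C\sum_in_i\|\Pi_i\bphi\|_{H^1}.
\end{equation}

Since $\|\Pi_i\bphi\|\leq2^{-i}\|\Pi_i\bphi\|_{H^1}$, estimate \eqref{pieces} yields $|g_j|\leq C\sum_in_i2^{-i/2}2^{-|i-j|}$. By \eqref{perturbation} we have $\dot g_j=s\kappa_j+B_j$, where
\[
\begin{aligned}
\kappa_j&=-(\partial\bU,\bPsi_j)-V(\partial\bU,\partial\bPhi_j),\\
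B_j&=-(\bA,\bPsi_j)-B(\bPhi_j)+\dot V\big[(\partial\bw,\Lambda_j\partial_V\bPsi)-(\bz,\Lambda_j\partial\,\partial_V\bPhi)\big].
\end{aligned}
\]
From \eqref{dyadic} and \eqref{pieces} we get $|\kappa_j|\leq C\sum_i2^{-|i-j|}$. From \eqref{pieces} and \eqref{AB} we get $|B_j|\leq C\sum_in_i2^{i/2}2^{-|i-j|}$; for the bracket it suffices that $\partial_V\bPsi$ and $\partial\,\partial_V\bPhi$ are bounded in $L^2$. Finally, $\partial\Lambda_j$ has norm at most $C2^j$ on $L^2$, while $\partial\bU$, $\bPsi$ and $\partial\bPhi$ are smooth in $V$ with values in $L^2$. Altogether,
\begin{equation}\label{gj}
|g_j|\leq C2^{-j/2}\alpha_j,\qquad|B_j|\leq C2^{j/2}\alpha_j,\qquad|\kappa_j|\leq C,\qquad|\dot\kappa_j|\leq C2^j .
\end{equation}

\paragraph{The displacement of the tip as seen at each scale.}
Define
\[
\bchi_j=\frac{\Pi_j\partial\bU}{\|\Pi_j\partial\bU\|^2},\qquad\xi_j=(\bw,\bchi_j).
\]
Then $(\partial\bU,\bchi_j)=1$. The \emph{lower} bound in \eqref{dyadic}, together with the upper bound for $\bPhi$, gives $\|\bchi_j\|+\|\partial_V\bchi_j\|\leq C2^{j/2}$. The first equation of \eqref{perturbation} shows that $\dot\xi_j=s+A_j$ with $A_j=(\bA,\bchi_j)+\dot V(\bw,\partial_V\bchi_j)$. As $\bchi_j$ lies in the range of $\Pi_j$,
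\begin{equation}\label{xij}
|\xi_j|\leq C2^{-j/2}\alpha_j,\qquad|A_j|\leq C2^{j/2}\alpha_j .
\end{equation}

\paragraph{The quadratic correction.}
Set
\[
Y_2=\sum_{j\geq0}\Big(\xi_jg_j-\tfrac12\kappa_j\xi_j^2\Big).
\]
The bounds on $\xi_j$ and $g_j$ do not use the term of $n_i$ that contains $\dot V$, so $|Y_2|\leq CQ$. In the derivative of each summand the terms $\pm s\kappa_j\xi_j$ cancel, leaving
\[
\frac d{dt}\Big(\xi_jg_j-\tfrac12\kappa_j\xi_j^2\Big)=s\,g_j+A_j(g_j-\kappa_j\xi_j)+\xi_jB_j-\tfrac12\dot\kappa_j\xi_j^2=s\,g_j+O(\alpha_j^2).
\]
The last step uses \eqref{gj} and \eqref{xij}. The absolute values of the right sides have a sum that is locally bounded in time, so we may integrate in $t$ and sum over $j$. By \eqref{alpha},
\[
\dot Y_2=s\,g+O(Q+\dot V^2).
\]
Subtracting this from \eqref{Y1} gives \eqref{tipidentity} with $Y=Y_1-Y_2$. Proposition \ref{p:tip} is proved.

\section{Convergence to the inertial equation of motion}\label{s:convergence}

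We now prove Proposition \ref{p:newton}. Throughout, $0\leq t\leq T/\eps$. The speed $V(t)$ stays in a compact subset of $[0,c_R)$ that does not depend on $\eps$. We have $\dot V=F(z)/m$ with $m=m(V)$. Also $|F|\leq C\eps$, and $F$ has Lipschitz constant at most $C\eps^2$. Put
\[
d=\ell-z,\qquad\theta=\bar P-p(V),\qquad Q=Q_{V(t)},\qquad\bar Q=\bar E-V\bar P-L(V).
\]
By \eqref{square} and \eqref{defect},
\begin{equation}\label{Qbar}
\bar Q\geq Q+(c_R-V)\,|\bar P-P|,\qquad\bar Q(0)=Q(0)\leq\eta^2 .
\end{equation}

We begin with a rough bound. Since $\eta\leq1$ and $\ell\leq c_RT/\eps$, we have $L(0)\leq E\leq\bar E\leq C$. Hence $\bu-\bar\bu$, $\bv$ and $P$ are bounded. By \eqref{defect} so is $\bar P$, and thus $\bar Q\leq C$. Now \eqref{Pexpand}, \eqref{Qbar} and Proposition \ref{p:tip} give
\begin{equation}\label{ddot}
m\,\dot d=\theta+\dot Y+O(\bar Q+\eps^2),\qquad|\theta|+|Y|\leq C\bar Q^{1/2}.
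\end{equation}
Divide by $m$, integrate, and integrate the term $\dot Y/m$ by parts. This gives
\begin{equation}\label{dbound}
|d(t)-d(t')|\leq C\big(\bar Q(t)^{1/2}+\bar Q(t')^{1/2}\big)+C\int_{t'}^t\big(\bar Q^{1/2}+\eps^2\big).
\end{equation}
Take $t'=0$ and use $\bar Q\leq C$, the Cauchy--Schwarz inequality and $t\leq T/\eps$ to obtain
\begin{equation}\label{gron1}
\eps^2d(t)^2\leq C\eps^2+C\eps\int_0^t\bar Q .
\end{equation}

Next we estimate $\bar Q$. Since $L'=-p$, Definition \ref{d:griffith} gives
\[
\bar Q(t)=\bar Q(0)+\int_0^t\big(F(\ell)\,\dot d-\dot V\theta\big)-\int_{[0,t]}V\,dR .
\]
The Stieltjes integral is nonnegative, because $V\geq0$ and $R$ is nondecreasing. Substituting \eqref{ddot} and $\dot V=F(z)/m$ we find
\[
F(\ell)\,\dot d-\dot V\theta=\frac{F(\ell)-F(z)}{m}\,\theta+\frac{F(\ell)}m\,\dot Y+O(\eps\bar Q+\eps^3).
\]
The terms of size $\eps\theta$ have cancelled. This is the step that singles out the mass $m=p'$.

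The first term on the right is at most $C\eps^2|d|\bar Q^{1/2}\leq C\eps(\eps^2d^2+\bar Q)$. The coefficient $F(\ell)/m$ is $O(\eps)$ and its time derivative is $O(\eps^2)$. So integration by parts gives
\[
\int_0^t\frac{F(\ell)}m\,\dot Y\leq C\eps\big(\bar Q(t)^{1/2}+\eta\big)+C\eps^2\int_0^t\bar Q^{1/2}
\leq\tfrac12\bar Q(t)+C(\eps^2+\eta^2)+C\eps\int_0^t\bar Q .
\]
Collecting these bounds and adding \eqref{gron1} we arrive at
\[
\bar Q(t)+\eps^2d(t)^2\leq C(\eps^2+\eta^2)+C\eps\int_0^t\big(\bar Q+\eps^2d^2\big).
\]
Gronwall's inequality on $[0,T/\eps]$ gives $\bar Q\leq C(\eps^2+\eta^2)$. Then \eqref{fieldbound} follows from \eqref{Qbar}, and \eqref{tipbound} follows from \eqref{dbound}. Proposition \ref{p:newton} is proved.

\section{Terminal velocity, stability and arrest}\label{s:terminal}

The remaining results come from a single inequality. Let $V\in[0,c_R)$ and $t\geq0$. By \eqref{defect} we have $E-VP\leq\bar E-V\bar P$. Using \eqref{square} and $R\geq0$ we obtain
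\begin{equation}\label{master}
L(V)+Q_V(t)\leq E(0)-VP(0)+\int_0^{\ell(t)}F(x)\,dx-V\int_0^tF(\ell(t'))\,dt' .
\end{equation}

Suppose first that $F>0$ is constant. Then \eqref{master} gives
\begin{equation}\label{lower}
F\,\ell(t)\geq L(V)+V\big(P(0)+Ft\big)-E(0)\qquad\hbox{for all }V\in[0,c_R).
\end{equation}
Choose $V$ so that $\delta=1/t$. Then $Vt\geq c_R(t-1)$, and \eqref{loglog} follows from \eqref{Lasym}. For steady initial data we have $E(0)=e(V_0)$ and $P(0)=p(V_0)$. The solution of \eqref{marder} satisfies $p(\dot z)=p(V_0)+Ft$ and $e(\dot z)=e(V_0)+Fz$. So for $V=\dot z(t)$ the right side of \eqref{lower} equals $Fz(t)$. This proves Proposition \ref{p:terminal}.

If $F\equiv0$, the right side of \eqref{master} is $L(V)+Q_V(0)$. This is part (i) of Proposition \ref{p:arrest}.

In part (ii) we have $E(0)=L(0)$. So \eqref{master} with $V=0$ gives $\int_0^{\eps\ell(t)}f\geq0$ for all $t$. The function $\int_0^Xf$ is negative just beyond $X_*$ and $\ell$ is continuous, hence $\eps\ell\leq X_*$. For the lower bound consider \eqref{newton} with $V_0=0$. Its solution moves forward at first and satisfies $e(X')-e(0)=\int_0^Xf$. Since $m>0$, the left side is comparable to $(X')^2$ on compact sets of speeds. The zeros of the right side at $0$ and $X_*$ are simple. Therefore $X$ increases to $X_*$ in a finite time $T$. Proposition \ref{p:newton} with $\eta=0$ gives $\ell(T/\eps)\geq X_*/\eps-C$, and $\ell$ is nondecreasing. Proposition \ref{p:arrest} is proved.

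\section{Conclusions}\label{s:conclusions}

We have shown that the inertia of a crack in a strip follows from plane elastodynamics and Griffith's criterion. The tip feeds momentum into the field at the rate $W-\G_c$, and among fields with a given momentum the steady crack has the least energy. When the driving force is small this keeps the field near the steady family, and the tip follows \eqref{marder} with the mass $-L''$ given by \eqref{Lformula}. For a constant positive force of any size, the same two balance laws drive the mean speed to $c_R$.

Several questions remain open. We have not shown that the $\log\log t$ lag in \eqref{loglog} is attained by the elastodynamic crack. Nor have we shown that the evolutions of Proposition \ref{p:existence} are unique or satisfy the energy equality. A toughness that depends on the crack speed would require control of the instantaneous tip velocity, whereas \eqref{tipbound} controls its averages. Finally, the stability proved here concerns motion along a straight path and does not address branching or oscillation of the path.

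\begin{thebibliography}{99}
\small
\bibitem{Achenbach} J.D. Achenbach, \emph{Wave Propagation in Elastic Solids}, North-Holland, 1973.
\bibitem{Broberg} K.B. Broberg, \emph{Cracks and Fracture}, Academic Press, 1999.
\bibitem{DalMasoLarsen} G. Dal Maso, C.J. Larsen, Existence for wave equations on domains with arbitrary growing cracks, Rend. Lincei Mat. Appl. 22 (2011) 387--408.
\bibitem{DLT16} G. Dal Maso, C.J. Larsen, R. Toader, Existence for constrained dynamic Griffith fracture with a weak maximal dissipation condition, J. Mech. Phys. Solids 95 (2016) 697--707.
\bibitem{DLT19} G. Dal Maso, C.J. Larsen, R. Toader, Existence for elastodynamic Griffith fracture with a weak maximal dissipation condition, J. Math. Pures Appl. 127 (2019) 160--191.
\bibitem{DLN} G. Dal Maso, G. Lazzaroni, L. Nardini, Existence and uniqueness of dynamic evolutions for a peeling test in dimension one, J. Differential Equations 261 (2016) 4897--4923.
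\bibitem{DermenjianGuillot} Y. Dermenjian, J.-C. Guillot, Scattering of elastic waves in a perturbed isotropic half space with a free boundary. The limiting absorption principle, Math. Methods Appl. Sci. 10 (1988) 87--124.
\bibitem{Eshelby69} J.D. Eshelby, The elastic field of a crack extending non-uniformly under general anti-plane loading, J. Mech. Phys. Solids 17 (1969) 177--199.
\bibitem{Eshelby70} J.D. Eshelby, Energy relations and the energy-momentum tensor in continuum mechanics, in \emph{Inelastic Behavior of Solids}, McGraw-Hill, 1970, 77--115.
\bibitem{FGSW} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, E. Wiedemann, Dissipative measure-valued solutions to the compressible Navier--Stokes system, Calc. Var. Partial Differential Equations 55 (2016) 141.
\bibitem{FinebergBouchbinder} J. Fineberg, E. Bouchbinder, Recent developments in dynamic fracture: some perspectives, Int. J. Fract. 196 (2015) 33--57.
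\bibitem{Freund} L.B. Freund, \emph{Dynamic Fracture Mechanics}, Cambridge University Press, 1990.
\bibitem{FGJS} J. Fr\"ohlich, S. Gustafson, B.L.G. Jonsson, I.M. Sigal, Solitary wave dynamics in an external potential, Comm. Math. Phys. 250 (2004) 613--642.
\bibitem{Goldman} T. Goldman, A. Livne, J. Fineberg, Acquisition of inertia by a moving crack, Phys. Rev. Lett. 104 (2010) 114301.
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987) 160--197.
\bibitem{Kanninen} M.F. Kanninen, A dynamic analysis of unstable crack propagation and arrest in the DCB test specimen, Int. J. Fract. 10 (1974) 415--430.
\bibitem{KKS} A. Komech, M. Kunze, H. Spohn, Effective dynamics for a mechanical particle coupled to a wave field, Comm. Math. Phys. 203 (1999) 1--19.
\bibitem{Kostrov} B.V. Kostrov, Unsteady propagation of longitudinal shear cracks, J. Appl. Math. Mech. 30 (1966) 1241--1248.
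\bibitem{LazzaroniNardini} G. Lazzaroni, L. Nardini, On the quasistatic limit of dynamic evolutions for a peeling test in dimension one, J. Nonlinear Sci. 28 (2018) 269--304.
\bibitem{LiuMarder} X. Liu, M. Marder, The energy of a steady-state crack in a strip, J. Mech. Phys. Solids 39 (1991) 947--961.
\bibitem{Marder} M. Marder, New dynamical equation for cracks, Phys. Rev. Lett. 66 (1991) 2484--2487.
\bibitem{MarderGross} M. Marder, S. Gross, Origin of crack tip instabilities, J. Mech. Phys. Solids 43 (1995) 1--48.
\bibitem{Movchan} N.V. Movchan, A.B. Movchan, J.R. Willis, Stability of a dynamic crack propagating in an elastic strip, Proc. 11th International Conference on Fracture, Turin, 2005.
\bibitem{vNS} J. von Neumann, I.J. Schoenberg, Fourier integrals and metric geometry, Trans. Amer. Math. Soc. 50 (1941) 226--251.
\bibitem{NicaiseSandig} S. Nicaise, A.-M. S\"andig, Dynamic crack propagation in a 2D elastic body: the out-of-plane case, J. Math. Anal. Appl. 329 (2007) 1--30.
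\bibitem{Nilsson} F. Nilsson, Dynamic stress-intensity factors for finite strip problems, Int. J. Fract. Mech. 8 (1972) 403--411.
\bibitem{Savare} G. Savar\'e, Regularity and perturbation results for mixed second order elliptic problems, Comm. Partial Differential Equations 22 (1997) 869--899.
\bibitem{Shatah} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985) 685--696.
\bibitem{Stroh} A.N. Stroh, A theory of the fracture of metals, Adv. Phys. 6 (1957) 418--465.
\end{thebibliography}

\end{document}
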